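\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Der}{{\rm Der}}
\newcommand{\Ex}{{\rm Ex}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Fr}{{\rm Frob}}
\newcommand{\N}{{\rm N}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\T}{{\bf T}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cS}{{\cal S}}
\newcommand{\m}{{\sf m}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{On the kernel of the map from deformation rings to Hecke rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

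Let $\rb:G_\Q\to GL_2(k)$ be an irreducible modular representation over a finite field of characteristic $p$. For semistable $\rb$ and odd $p$, the theorem of [W] and [TW] says that the natural surjection
$$R_\Sigma\to\T_\Sigma$$
from a deformation ring onto a Hecke ring is an isomorphism of complete intersections. Here $\Sigma$ is the set of primes at which the deformations need not be minimally ramified. Khare [Kh] gave a proof for $p>5$ that avoids patching.

The theorem has been extended to arbitrary ramification [D], to Fontaine--Laffaille weights [DFG], to totally real fields ([F], [T]) and to $p=2$ [Di]. These results assume the Taylor--Wiles hypothesis: $\rb$ stays absolutely irreducible when $\zeta_p$ is adjoined, and has non-solvable image if $p=2$. So does the recent finiteness theorem of [EGPZ]. Without that hypothesis, the results closest to ours are of two kinds.
\begin{enumerate}
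\item Lifts to characteristic zero are modular in many cases ([SW], [A], [Th], [P]), and their adjoint Selmer groups vanish [NT]. This describes $R_\Sigma[1/p]$.
\item In Serre's examples of level 13, with $p=2$ or 3, the minimal Hecke ring is zero (see [Ri1], and Section 6.4 of [A1]).
\end{enumerate}

Here we drop the hypothesis and determine exactly when the theorem holds. We work in Fontaine--Laffaille weights over a totally real field $F$ in which $p$ is unramified. We allow $p=2$ if $F=\Q$ and $\rb$ is ramified at 2 and $\infty$. The map is an isomorphism of complete intersections unless $\Sigma$ is empty, $p\le3$ and $\rb$ is induced from $K=F(\zeta_{2p})$ (Theorem \ref{iso}).

Our main result, Theorem \ref{main}, settles the remaining case, in which both halves of the classical theorem can fail. The deformation ring is then cut out by the product of an alternating $m\times m$ matrix and a vector, and the parity of $m$ is given by a local formula. For odd $m$ the map is an isomorphism. For even $m$ its kernel is the group algebra over $k$ of the $p$-part of the relative class group of $K$. The Hecke ring is never a complete intersection for $m>2$, and for odd $m>2$ it is not Gorenstein. All these failures occur over $\Q$ in weight 2 with cyclotomic determinant (Corollary \ref{examples}). In contrast with the examples of [BKM], all the local deformation rings involved are smooth.

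The proof of Theorem \ref{iso} develops Khare's method and uses no patching. As in [Kh], we kill a dual Selmer group with auxiliary primes and then remove them by a monodromy computation in the manner of [RT]. Each auxiliary prime contributes one relation $xy=0$. We show that $x$ and $y$ form an exact periodic complex on modular forms, and that this forces freeness (Proposition \ref{free}). For Theorem \ref{main}, global reciprocity gives one relation among the equations of the deformation ring, and the parity is read off from elliptic points.

\section{Deformation rings and Hecke rings}

Let $F$ be a totally real field in which $p$ is unramified, let $2\le\kappa\le\max(2,p-1)$, and let $\rb:G_F\to GL_2(k)$ be continuous and absolutely irreducible. Put $\cO=W(k)$. Enlarging $k$ affects none of our assertions, and we do so freely. Let $\varepsilon$ and $\omega$ be the $p$-adic and mod $p$ cyclotomic characters, and let $\psi$ be the Teichm\"uller lift of $\omega^{1-\kappa}\det\rb$. {\it All lifts of $\rb$ will have determinant $\psi\varepsilon^{\kappa-1}$.} Frobenius elements are arithmetic. We assume:
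\begin{itemize}
\item $\rb$ has a lift $\rho_{\pi_0}$ attached to a cuspidal Hilbert newform $\pi_0$ of parallel weight $\kappa$. The form $\pi_0$ is unramified at each $v|p$, except that if $\kappa=2$ and $\rb$ is not finite at $v$, it is an unramified twist of the Steinberg representation there.
\item If $p=2$, then $F=\Q$ and $\rb$ is ramified at 2 and at $\infty$.
\end{itemize}
The level of $\pi_0$ away from $p$ is arbitrary. For $F=\Q$ and $\kappa=2$, the first condition holds whenever $\rb$ is odd, $\psi$ is unramified at $p$, and $\rb$ is finite or Selmer at $p$. This follows from Serre's conjecture [KW] and Carayol's lemma at an auxiliary level.

\subsection{Deformation rings}

Fix a finite set $\Sigma$ of primes not dividing $p$. For each place $v$ we define a quotient $R_v$ of the universal lifting ring of $\rb|_{G_v}$.
\begin{itemize}
\item[(a)] If $v|\infty$ or $v\in\Sigma$, we allow all lifts.
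\item[(b)] If $v|p$ and $\pi_0$ is unramified at $v$, we take the crystalline lifting ring with Hodge--Tate weights $0,\kappa-1$.
\item[(c)] At the other $v|p$, and at the $v\notin\Sigma$ prime to $p$ where $\rb|_{I_v}$ is a twist of a non-trivial unipotent representation, we take the lifts conjugate to $\left(\begin{smallmatrix}\varepsilon\mu&*\\0&\mu\end{smallmatrix}\right)$ with $\mu|_{I_v}$ of order prime to $p$.
\item[(d)] Elsewhere we take the lifts that are conjugate on $I_v$ to a fixed minimal lift with finite inertial image. If $\rb(I_v)$ has order prime to $p$, this means that $\rho(I_v)\simeq\rb(I_v)$.
\end{itemize}

We use the following known facts (Sections 2.4.1 and 2.4.4 of [CHT], and Section 3 of [KW]). For $v\notin\Sigma$, the ring $R_v$ has relative dimension $2$, $3+[F_v:\Q_p]$ or $3$ over $\cO$, according as $v|\infty$, $v|p$ or neither. It is a power series ring, unless $p=2$ and we are in case (c), or in case (d) with $\rb(I_v)$ of even order. We call these last places {\it signed}. At a signed place $R_v=R_v^+[\xi]/(\xi^2-1)$, where $R_v^+$ is a power series ring and $\xi$ records a twist by the unramified character $\Fr_v\mapsto\xi$.

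Let $R_\Sigma$ be the universal ring for deformations of $\rb$ satisfying these local conditions.

More generally, let $R$ be the global ring defined by any conjugation-invariant quotients $R_v$ which impose the unramified condition outside a finite set $S\supset\{v|p\infty\}$. Let $\rho$ be a universal lift, and put
$$V=\Ad^0\rho,\qquad \overline V=V\otimes_Rk,\qquad \cD=V(-1)_{G_F},\qquad d=\dim_k\cD\otimes_Rk.$$
For an $R$-module $E$ of finite order, let $\Ex(R,E)$ be the group of square-zero $\cO$-algebra extensions $R'$ of $R$ by $E$. If $R=P/J$ with $P$ a power series ring, it is the cokernel of $\Der(P,E)\to\Hom_P(J,E)$. Let $\Ex_0(R,E)$ be the subgroup of those $R'$ to which every map $R_v\to R$ lifts.

We view $\Der(R_v,E)$ as a group of cocycles of $G_v$ in $V\otimes E$. Their classes define a Selmer group, and we write $H^1_\perp(E)$ for the dual Selmer group. Local duality gives maps $H^2(G_v,V\otimes E)\to\cD\otimes E$. For finite $v$ the source is $(V\otimes E)(-1)_{G_v}$ and the map is onto.

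\begin{lemma}\label{obs}
{\rm (i)} We have
$$|\Ex_0(R,E)|\le|H^1_\perp(E)|=|\Der(R,E)|\cdot|\cD\otimes E|\cdot\prod_{v\in S}\frac{|E|^3}{|\Der(R_v,E)|}.$$
{\rm (ii)} For any extension $R'$, the obstructions ${\rm ob}_v\in H^2(G_v,V\otimes E)$ to lifting $\rho|_{G_v}$ to $R'$ have sum zero in $\cD\otimes E$.
\end{lemma}

\pf The ${\rm ob}_v$ are the restrictions of a global class, so (ii) is part of the Poitou--Tate sequence.

The group $M_2(E)/E$ acts freely by conjugation on the lifts of $\rho$ to $R\oplus E$ that satisfy the local conditions, and the quotient is $\Der(R,E)$. So $|\Der(R,E)|$ is the order of the Selmer group divided by $|H^0(G_F,V\otimes E)|$. The equality in (i) is now the Greenberg--Wiles formula.

For $R'\in\Ex_0$ the global obstruction is locally trivial. If it vanishes, comparing a global lift with admissible local lifts gives a class in the cokernel of the map that defines the Selmer group. If this class vanishes too, then $\rho$ has an admissible lift to $R'$, and $R'$ splits by universality. Both classes are additive in $R'$. By Poitou--Tate, the orders of the two groups in which they lie have product $|H^1_\perp(E)|$. \eop

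If every $R_v$ is a power series ring of the dimension given above, the product over $S$ in (i) equals 1.

\begin{lemma}\label{twist}
We have $d\le1$, so $\cD$ is isomorphic to a quotient of $R$. A local homomorphism $R\to B$, with $B$ complete with residue field $k$, factors through this quotient if and only if $\rho\otimes B$ is induced from a quadratic extension $K/F$ whose character $\eta_K$ equals $\varepsilon$ in $B$.
\end{lemma}

\pf Some element of $\rb(G_{F(\zeta_p)})$ has distinct eigenvalues. Otherwise the projective image of $G_{F(\zeta_p)}$ would be a normal $p$-subgroup, hence trivial by irreducibility, and that of $G_F$ would be cyclic. The coinvariants of such an element on $\overline V$ have dimension 1, so $d\le1$.

By the trace pairing, a surjection $\cD\otimes B\to B$ is a residually non-zero $X\in M_2(B)/B$ with $\rho(g)X\rho(g)^{-1}=\varepsilon(g)^{-1}X$ for all $g$. By irreducibility $X$ has two distinct residual eigenlines. So in a suitable basis $X$ is a unit multiple of ${\rm diag}(1,0)$. Then $\rho$ permutes the two axes, and the elements that exchange them act on $X$ by $-1$. The converse is clear. \eop

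Thus $d=1$ exactly when $p=2$ and $\rb$ is dihedral, or $p=3$ and $\rb$ is induced from $F(\zeta_3)$.

\begin{definition}
The pair $(\rb,\Sigma)$ is {\bf exceptional} if $\Sigma=\emptyset$, $p\le3$ and $\rb$ is induced from the quadratic extension $F(\zeta_{2p})$ of $F$.
\end{definition}

The next result is a variant of the usual presentation of deformation rings (compare Proposition 8.2 of [HP]).

\begin{prop}\label{balanced}
If $(\rb,\Sigma)$ is not exceptional, then $R_\Sigma\simeq\cO[[z_1,\dots,z_g]]/(f_1,\dots,f_g)$ for some $g$.
\end{prop}

\pf Take $g=\dim\Der(R_\Sigma,k)$. The number of relations needed is $\dim\Ex(R_\Sigma,k)$. Put $o_v=\dim H^2(G_v,\overline V)$ for $v\in\Sigma$, $o_v=1$ for signed $v$, and $o_v=0$ otherwise. Lemma \ref{obs} and the local Euler characteristic formula give
$$\dim\Ex_0(R_\Sigma,k)\le g+d-\sum o_v.$$
The subspace $\Ex_0$ is cut out by $\sum o_v$ linear equations. They are ${\rm ob}_v=0$ for $v\in\Sigma$, and $\tilde\xi^2-1=0$ for signed $v$, where $\tilde\xi$ lifts $\xi$. So it suffices to show, when $d=1$, that Lemma \ref{obs}(ii) is a non-trivial relation among these equations. This is clear if $\Sigma\ne\emptyset$.

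Otherwise $p=2$ and $\rb$ is induced from a field $K\ne\Q(i)$, which is imaginary because $\rb$ is ramified at $\infty$. Some signed place $v$ ramifies in $K$. Indeed, any odd ramified prime is signed, and if $K=\Q(\sqrt{-2})$ then $\rb|_{I_2}$ has Kummer class $-2$ and is not finite. At this place ${\rm ob}_v=(\tilde\xi^2-1)\partial c$. Here $c\in H^1(G_v,k)$ is the non-trivial unramified class, and $\partial$ is the boundary map of $0\to\overline V\to\Ad\,\rb\to k\to0$. The dual boundary map sends ${\rm diag}(1,0)$ to the class of $K/\Q$. This class pairs non-trivially with $c$ since it is ramified at $v$. So $\partial c$ has non-zero image in $\cD\otimes k$. \eop

\subsection{Hecke rings}

Consider the newforms $\pi$ of parallel weight $\kappa$ for which $\rho_\pi$ gives a point of $R_\Sigma$. Their conductors are bounded, so there are finitely many. Let $\T_\Sigma$ be the $\cO$-subalgebra of $\prod_\pi\overline\Q_p$ generated by the Hecke operators $T_v$ at the good primes. It is zero if there is no such $\pi$. Since $R_\Sigma$ is topologically generated by traces [Ca], we have a surjection $R_\Sigma\to\T_\Sigma$. We use local-global compatibility for $\rho_\pi$ at all finite places ([Ca1], [T1], [Ki1]) without further comment.

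\subsection{Comparison of deformation rings and Hecke rings}

\begin{theorem}\label{iso}
The ring $R_\Sigma$ is finite over $\cO$, and the kernel of $R_\Sigma\to\T_\Sigma$ is its $\cO$-torsion. If $(\rb,\Sigma)$ is not exceptional, then $R_\Sigma\to\T_\Sigma$ is an isomorphism of complete intersections.
\end{theorem}

In the exceptional case write $K=F(\zeta_{2p})$ and $\rb=\Ind_K^F\chi$, and let $\chi^c$ be the conjugate of $\chi$. Let $C$ be the Sylow $p$-subgroup of the cokernel of ${\rm Cl}_F\to{\rm Cl}_K$. For $v\nmid p$, let $n_v$ be the conductor exponent of $\chi/\chi^c$ at a prime of $K$ above $v$.

\begin{theorem}\label{main}
Suppose that $(\rb,\emptyset)$ is exceptional. There is a natural surjection $R_\emptyset\to k[C]$. Let $m$ be the least number of generators of its kernel.
\begin{enumerate}
\item We have $m\equiv1+[F:\Q]+\sum_{v\ {\rm inert\ in}\ K}n_v\pmod2$.
\item If $m$ is odd, then $R_\emptyset\to\T_\emptyset$ is an isomorphism. If $m$ is even, its kernel is isomorphic to $k[C]$.
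\item We have $R_\emptyset\simeq P'/(Ma)$. Here $P'$ is a local complete intersection of dimension $m$, the column $a=(a_1,\dots,a_m)$ is a regular sequence with $P'/(a)=k[C]$, and $M$ is an alternating $m\times m$ matrix with entries in the maximal ideal of $P'$.
\item The ring $\T_\emptyset$ is zero if and only if $m=0$. For $m>0$, it is a complete intersection if and only if $m\le2$, and it is Gorenstein if and only if $m=1$ or $m$ is even.
\end{enumerate}
\end{theorem}

For $F=\Q$ the group $C$ is trivial. Then $P'$ is regular and $m$ is the embedding dimension of $R_\emptyset$. Serre's examples have $m=0$.

\begin{cor}\label{overQ}
Let $F=\Q$. The map $R_\Sigma\to\T_\Sigma$ fails to be an isomorphism exactly when $(\rb,\Sigma)$ is exceptional and $\sum_{\ell\ {\rm inert}}n_\ell$ is even. Its kernel then has length one. If $\rb$ is semistable, the map is always an isomorphism of complete intersections, also for $p=2$.
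\end{cor}

\begin{cor}\label{examples}
Let $F=\Q$, $p=3$ and $K=\Q(\sqrt{-3})$. For a prime $\ell\equiv\pm1\pmod{12}$, let $\chi_\ell$ be a ring class character of $K$ of conductor $\ell$ and order 4. The following representations have determinant $\omega$ and are finite at 3.
\begin{enumerate}
\item For $\rb=\Ind\,\chi_{229}$, we have $\T_\emptyset\ne0$, and $R_\emptyset\to\T_\emptyset$ is not injective.
\item For $\rb=\Ind\,\chi_{107}$, we have $R_\emptyset\simeq\T_\emptyset$, and this ring is not Gorenstein.
\item For $\rb=\Ind\,\chi_{47}\chi_{911}$, the ring $\T_\emptyset$ is Gorenstein but not a complete intersection.
\end{enumerate}
\end{cor}

\section{Proof of Theorem \ref{iso}}

In this section $\cO$ may be the ring of integers of any sufficiently large finite extension of $\Q_p$, with uniformiser $\varpi$. The results of Section 2.1 hold for such $\cO$ with the same proofs.

\subsection{Some preliminaries}

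We need two results from commutative algebra. The first is the criterion of Wiles and Lenstra (Theorem 5.3 of [DDT]).

\begin{theorem}\label{WL}
Let $R\to T\to\cO$ be surjections of complete Noetherian local $\cO$-algebras, with $T$ finite flat. Put $\wp=\ker(R\to\cO)$, and suppose that the image $\eta$ of ${\rm Ann}_T(\wp T)$ in $\cO$ is non-zero. Then $|\cO/\eta|\le|\wp/\wp^2|$, with equality if and only if $R\to T$ is an isomorphism of complete intersections.
\end{theorem}

The second replaces patching. It is in the spirit of the freeness criteria of [Br] and [BIK], and of the use in [AB] of modules of maximal complexity to detect finite projective dimension. Say that a pair $(x,y)$ is {\it exact} on a module $M$ if $\ker x=yM$ and $\ker y=xM$.

\begin{prop}\label{free}
Let $x_1,y_1,\dots,x_r,y_r$ lie in the maximal ideal of $P=\cO[[z_1,\dots,z_r]]$. Let $M\ne0$ be a finitely generated $P$-module killed by all the $x_iy_i$, and put $M_i=M/(x_1,\dots,x_i)M$. Suppose that $(x_i,y_i)$ is exact on $M_{i-1}$ for each $i$, and that $M_r$ is finite free over $\cO$. Then $M$ is free over $P/(x_1y_1,\dots,x_ry_r)$.
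\end{prop}

\pf Let $\cK$ and $\cK'$ be the Koszul algebras over $P$ with generators $e_i$ and $e_i'$, where $de_i=x_iy_i$ and $de_i'=x_i$. Map $\cK$ to $\cK'$ by $e_i\mapsto y_ie_i'$, and view $M$ as a differential graded $\cK$-module in degree 0.

A free resolution of $\cK'$ over $\cK$ is obtained by adjoining the $e_i'$ and divided power variables $t_i$ with $dt_i=y_ie_i'-e_i$. Hence $\cK'\otimes^L_\cK M$ is the tensor product of $M$ with the $r$ complexes
$$\cdots\to P\xrightarrow{x_i}P\xrightarrow{y_i}P\xrightarrow{x_i}P.$$
Taking these one at a time, we see from the hypothesis that it is quasi-isomorphic to $M_r$.

The complex $k\otimes_P\cK'=\bigwedge k^r$ has zero differential, and $\cK$ acts on it through $k$. Therefore
$${\rm Tor}^P_*(k,M_r)\simeq{\textstyle\bigwedge^*}k^r\otimes_k{\rm Tor}^\cK_*(k,M).$$
As $M_r$ has depth 1, the left side vanishes above degree $r$. So ${\rm Tor}^\cK_*(k,M)$ is concentrated in degree 0. A minimal set of generators of $M$ gives a map $\cK^s\to M$ whose cone is killed by $k\otimes^L_\cK-$. By Nakayama's lemma the cone is acyclic, and $M\simeq H_0(\cK)^s$. \eop

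We use two kinds of {\it auxiliary primes} $q\nmid p$, at both of which $\rb$ is unramified. Let $t$ generate the ${\bf Z}_p$-quotient of $I_q$.

{\it Type I (Taylor--Wiles).} Here $\N q\equiv1\pmod p$ and $\rb(\Fr_q)$ has distinct eigenvalues, one of which we call $\bar\alpha$. Let $\Delta_q=\langle\delta\rangle$ be the Sylow $p$-subgroup of $(\cO_F/q)^\times$. Every lift is a sum of two tame characters, and we let $R_q=\cO[\Delta_q][[z_1,z_2,z_3]]$ be the full lifting ring. Put $x_q=\delta-1$ and $y_q=\sum_{\sigma\in\Delta_q}\sigma$. Put $Z_q={\rm diag}(1,-1)$ in an eigenbasis of Frobenius.

{\it Type II (Ramakrishna [R]).} Here $\rb(\Fr_q)$ is not scalar and has eigenvalues $\bar\alpha$ and $\N q\,\bar\alpha$. Fix a lift $\alpha\in\cO$ of $\bar\alpha$ such that $\N q\,\alpha^2$ is the prescribed determinant. Let $\Phi$ be the universal lift of $\rb(\Fr_q)$, over $\cO[[z_1,z_2,z_3]]$. Let $b$ be a residually non-zero column of $\Phi-\alpha$, and let $Z_q$ be the nilpotent map $b'\mapsto\det(b,b')b$. Put $y_q={\rm tr}\,\Phi-(1+\N q)\alpha$. Then $\Phi Z_q\Phi^{-1}\equiv\N q\,Z_q$ modulo $y_q$. So $\Fr_q\mapsto\Phi$, $t\mapsto1+x_qZ_q$ defines a lift over
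$$R_q=\cO[[z_1,z_2,z_3,x_q]]/(x_qy_q).$$
This is a reduced flat quotient of the lifting ring. Its points in characteristic zero are the unramified lifts and the Steinberg lifts with Frobenius eigenvalues $\N q\,\alpha,\alpha$. Hence it is conjugation-invariant.

In both cases $\Der(R_q,k)$ has dimension 4. It is spanned by the unramified cocycles and one cocycle with $t\mapsto Z_q$. So adding $q$ replaces $H^1_\perp(k)$ by the subspace of classes $c$ with $\langle c(\Fr_q),Z_q\rangle=0$.

\begin{lemma}\label{cheb}
For each non-zero $c\in H^1(G_F,\overline V^*(1))$ there are infinitely many auxiliary primes $q$ with $\langle c(\Fr_q),Z_q\rangle\ne0$.
\end{lemma}

\pf If $p$ is odd and $\rb|_{G_{F(\zeta_p)}}$ is absolutely irreducible, primes of type I suffice. This is the usual lemma (Theorem 2.49 of [DDT], Proposition 3.2.5 of [Ki]). Its exception at $p=5$ does not arise, since then $[F(\zeta_5):F]=4$.

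In the other cases, let $L$ be the field cut out by $\Ad\,\rb$ and $\omega$, and put $\Gamma={\rm Gal}(L/F)$. The two types make sense for elements $g\in G_F$, and by Chebotarev we need one such $g$ with $\langle c(g),Z_g\rangle\ne0$. Let $W$ be the submodule spanned by $c(G_L)$. It is enough to find $g$ with $Z_g$ not orthogonal to $W$, since we may then multiply $g$ by an element of $G_L$.

Suppose $p$ is odd. Then $\rb$ is induced from the quadratic subfield $K$ of $F(\zeta_p)$, and $\Gamma$ has order prime to $p$. So $W\ne0$, and $W(-1)$ contains an irreducible summand $W_0$ of $\overline V^*\simeq\overline V$. If $W_0$ is the line $\eta_K$, any $g$ of type I will do. If not, there is a $g$ of trace zero with $\omega(g)=-1$ which acts non-trivially on $W_0$:
\begin{itemize}
\item If $\dim W_0=2$, take a complex conjugation, as in [Th].
\item If $\dim W_0=1$, the projective image is a four-group and $W_0$ is a quadratic character that is non-trivial on $G_{F(\zeta_p)}$. Take $g$ on which both it and $\omega$ are $-1$.
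\end{itemize}
Such a $g$ is of type II for both choices of $\bar\alpha$, and the two elements $Z_g$ span the $(-1)$-eigenspace of $g$ on $\overline V$. One of them is not orthogonal to $W_0$.

Suppose $p=2$. Then $\overline V^*=\Ad\,\rb/k$, and $\Gamma$ is dihedral of twice odd order or is $SL_2({\bf F}_{2^s})$ with $s\ge2$. If the trace is non-zero on $W$, any $g$ of type I will do, as $Z_g=1$. If $W\ne0$ has trace zero, it is the irreducible module $\overline V/k$, and any involution of $\Gamma$ will do.

There remains the case $W=0$, in which $c$ comes from $\Gamma$. We have $H^1(\Gamma,\Ad\,\rb)=0$. In the dihedral case this holds because $\Ad\,\rb$ is free over a Sylow 2-subgroup, and otherwise it is Lemma 42 of [Di]. So $c$ has non-zero image in $H^2(\Gamma,k)$. That group is detected on an involution $g=1+Z$. This is clear for dihedral $\Gamma$; for $s\ge3$ the group is zero; and for $s=2$ it is spanned by the class of $SL_2({\bf F}_5)$. The restricted class is the scalar $X+gXg^{-1}={\rm tr}(ZX)$, where $X$ lifts $c(g)$. Thus $\langle c(g),Z_g\rangle\ne0$. \eop

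\subsection{Quaternionic forms and base change}

Suppose for the moment that $[F:\Q]$ is even, and let $D$ be the quaternion algebra ramified exactly at the infinite places. Write $D_f^\times$ for its group of finite ad\`elic units. Let $U\subset D_f^\times$ be an open subgroup that contains the centre and is compact modulo it. We write $\cS(U)$ for the space of functions
$$f:D^\times\backslash D_f^\times\to\cL={\textstyle\bigotimes_{F\to\overline\Q_p}}{\rm Sym}^{\kappa-2}\cO^2,\qquad f(gh)=h^{-1}f(g)\quad(h\in U),$$
{\it localised at the maximal ideal $\m$ attached to $\rb$}. The centre acts so as to match our determinant (see Section 1 of [T]). Thus $\Fr_v$ has characteristic polynomial $X^2-T_vX+\N v\,s_v$, where $s_v=\psi(\Fr_v)\N v^{\kappa-2}$.

Up to the centre, $U_v$ is $GL_2(\cO_v)$ unless we say otherwise. We write $U_0(v^n)$ for the usual subgroup, and $U_1(v)\subset U_0(v)$ for the matrices whose diagonal entries agree mod $v$. If $\alpha^2=s_v$, the {\it special level with parameter $\alpha$} is the group generated by $U_0(v)$ and $w=\left(\begin{smallmatrix}0&1\\\varpi_v&0\end{smallmatrix}\right)$, with the condition $wf=-\alpha f$. At a place $v|p$ where $\pi_0$ is Steinberg, we use the special level with the parameter of $\pi_0$.

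We always take $U_u=U_1(u)$ at one prime $u$ of type I whose residue characteristic exceeds $2[F:\Q]+1$. Then no non-trivial torsion element of $D^\times/F^\times$ is conjugate into $U_u$. Indeed, the ratio of its eigenvalues would be a root of unity, of degree at most 2 over $F$, congruent to 1 at $u$. It follows that $\cS(U)/\varpi$ depends only on $\cL/\varpi$, and that $\cS(U)$ is dual to the corresponding space for the dual of $\cL$.

The following form of Ihara's lemma is well known (see Section 3 of [T]). It applies to the dual coefficients too.

\begin{lemma}\label{ihara}
Let $v\nmid p$, let $U_v=GL_2(\cO_v)$, and put $\beta={\rm diag}(1,\varpi_v)$. The map $(f_0,f_1,f_2)\mapsto f_0+\beta f_1+\beta^2f_2$ on $\cS(U)^3$ is injective modulo $\varpi$.
\end{lemma}

\pf In a vanishing sum, the last non-zero term is fixed by the stabiliser of a vertex of the tree of $SL_2(F_v)$, and also by an element that moves this vertex. So it is fixed by $SL_2(F_v)$. By strong approximation it factors through the reduced norm. This contradicts the irreducibility of $\rb$. \eop

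Call $R_\Sigma$ {\it good} if it is finite over $\cO$ and $R_\Sigma[1/p]\simeq\T_\Sigma[1/p]$. A finite $\cO$-algebra with a presentation as in Proposition \ref{balanced} is a flat complete intersection. So Theorem \ref{iso} will follow once we show that $R_\Sigma$ is good.

Let $F'/F$ be a tower of totally real solvable extensions, linearly disjoint from the field cut out by $\rb$. Its behaviour at finitely many primes can be prescribed (Lemma 4.1.2 of [CHT]). We ask that the places $v|p$ split completely, except that a signed $v|2$ should have unramified local degree 2. In that case $\xi$ disappears on restriction, and over $F'$ we use the smooth ring $R_v^+$. Let $\Sigma'$ consist of the primes of $F'$, not dividing $p$, that lie over $\Sigma$ or over a ramified prime of $\rb$.

If the ring $R_{\Sigma'}$ over $F'$ is good, then so is $R_\Sigma$. Indeed, the map $R_{\Sigma'}\to R_\Sigma$ is finite (see Lemma 1.2.3 of [BLGGT]). The points of $R_\Sigma[1/p]$ are modular by solvable descent. Their tangent spaces vanish, because restriction to $G_{F'}$ is injective on $H^1$ in characteristic zero.

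We now lower the level by the argument of [SW1]. After a first base change, $[F:\Q]$ is even, $\rb$ is unramified outside $p$, and each ramified prime $v\nmid p$ of $\pi_0$ is Steinberg with $\N v\equiv1\pmod{p^2}$. Take level $U_0(v)$ at these primes, and twist $\cL$ by a character of order $p^2$ of the ratio of the diagonal entries. This does not change $\cS(U)/\varpi$. So $\rb$ arises from a form that is a principal series at all these $v$ and at $u$. A second base change makes it unramified there.

{\it For the rest of Section 3 we may therefore assume that $[F:\Q]$ is even, that $\rb$ and $\pi_0$ are unramified outside $p$, and that $R_v$ is a power series ring for all $v|p\infty$.} We no longer have $F=\Q$ when $p=2$. In Section 2.1 that assumption was used only to describe the local rings and to treat $\Sigma=\emptyset$ in Proposition \ref{balanced}.

\subsection{Exactness at the auxiliary primes}

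Fix $u\notin\Sigma$ as above, and let $Q\ni u$ be a finite set of auxiliary primes. Let $R^Q$ be the ring of deformations that are unramified outside $Q$ and $p$ and satisfy our local conditions there.

Take level $U_1(q)$ at the primes of type I, and the special level with parameter $\alpha$ at those of type II. Let $M^Q$ be the summand of $\cS(U)$ on which the operator ${\bf U}_q$ has residual eigenvalue $\bar\alpha$ for each $q$ of type I. Each newform that gives a point of $R^Q$ occurs once in $M^Q\otimes\overline\Q_p$, and no other newform occurs. So $R^Q$ acts on $M^Q$ through a reduced Hecke algebra, and $\Delta_q$ acts by diamond operators.

\begin{prop}\label{exact}
{\rm (i)} For $q\in Q$, $q\ne u$, the pair $(x_q,y_q)$ is exact on $M^Q$, and $M^Q/x_qM^Q\simeq M^{Q\setminus\{q\}}$.

{\rm (ii)} If $d=0$, then $M^{\{u\}}$ is free over $\cO[\Delta_u]$.
\end{prop}

\pf (i) Write $M=M^Q$ and $M'=M^{Q\setminus\{q\}}$, and drop the index $q$ from $x,y,Z$.

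For type I this is standard (Section 2 of [T], Section 7 of [KW]). The level at $u$ makes $\Delta_q$ act freely on $D^\times\backslash D_f^\times/U$, so $M$ is free over $\cO[\Delta_q]$. Its coinvariants are the $\bar\alpha$-part at level $U_0(q)$. No form at that level is new at $q$, and the degeneracy maps identify this part with $M'$.

Let $q$ be of type II. Define $i:M'\to M$ by $i(f)=f-\alpha^{-1}wf$, and let $j:M\to M'$ be the trace from $U_0(q)$ to $GL_2(\cO_q)$. By Lemma \ref{ihara}, $i$ is injective with torsion-free cokernel. The map $j$ is adjoint to the map $i$ for the dual coefficients, so it is onto. We have
$$ji=1+\N q-\alpha^{-1}T_q=-\alpha^{-1}y.$$
On a form that is unramified at $q$ we have $x=0$ and $y\ne0$. On a form that is Steinberg at $q$ we have $y=0$, $j=0$ and $x\ne0$. Hence $y=-\alpha\,ij$ on $M$, and so
$$\ker x=iM'=yM,\qquad\ker y=\ker j,\qquad M/\ker y\simeq M'.$$
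It remains to show that the inclusion $xM\subset\ker j$ is an equality. Let $\theta\in\cO$ be the determinant of $x$ on $(M/iM')[1/p]$. Then $M/(iM'+xM)$ has order $|\cO/\theta|$. As $iM'\cap\ker j=0$, it suffices to prove that
\begin{equation}\label{order}
|M/(iM'+\ker j)|=|\cO/\theta|.
\end{equation}

As in [Ri] and [RT], we compute a component group in two ways. Let $D'$ be the quaternion algebra ramified at $q$ and at all real places but one. Let $X$ be its Shimura curve of level $U^qD_q'^\times$. It carries the local system given by $\cL$ and by the unramified character of $D_q'^\times$ that corresponds to our Steinberg representation. Put $H=H^1(X_{\overline F},\cL)_\m$.

By the theorem of \v Cerednik and Drinfeld [V], $X$ becomes a union of Mumford curves over the maximal unramified extension of $F_q$. Its dual graph is $D^\times\backslash({\cal T}\times D_f^{q\times}/U^q)$, where ${\cal T}$ is the tree at $q$. The uniformising groups are torsion-free because of the level at $u$, so the semistable model is regular. The cochain complex of the graph, localised at $\m$, is $i:M'\to M$. The vanishing cycle sequence is therefore
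$$0\to M/iM'\to H\to\ker j\to0.$$
By the Picard--Lefschetz formula, $t-1$ acts on $H$, up to a unit, through the natural map $\ker j\to M/iM'$ (see Sections 1 and 3 of [Ra]). So $H$ is torsion-free, and the torsion submodule of $H/(t-1)H$ is $M/(iM'+\ker j)$.

On the other hand, by [Ca1], $H\otimes\overline\Q_p$ is the sum of the $\rho_\pi$ for the $\pi$ that occur in $M/iM'$, up to a fixed twist unramified at $q$. After untwisting, $R^Q[G_F]$ therefore acts on $H$ through its quotient $M_2(R^Q)$. So $H\simeq\rho\otimes H'$, where $H'[1/p]\simeq(M/iM')[1/p]$. Now $t-1$ acts as $xZ$, and $Z$ is conjugate to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The torsion submodule of $H/(t-1)H$ is thus $H'/xH'$, of order $|\cO/\theta|$. This proves (\ref{order}).

(ii) This is the elliptic point argument familiar from Carayol's lemma. Let $\sigma\in\Delta_u$ have order $p$. If $M^{\{u\}}$ is not free over the cyclic group $\Delta_u$, then $\hat H^0(\langle\sigma\rangle,M^{\{u\}}/\varpi)\ne0$. Choose a Hecke eigenvector in this group, represented by a $\sigma$-invariant form $f$. Free orbits contribute nothing to Tate cohomology. So there is a fixed point $z\in D^\times\backslash D_f^\times/U$ at which $f(z)$ is not a norm.

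The fixed point comes from an element $\gamma\in D^\times$ of order $p$ modulo $F^\times$. For almost all $v$ inert in $F(\gamma)$, the element $\gamma$ permutes freely the $\N v+1$ cosets that define $T_v$. Then $(T_vf)(z)$ is a norm, and so ${\rm tr}\,\rb(\Fr_v)=0$. Hence $\rb$ is induced from $F(\gamma)$, and this field is $F(\zeta_p)$ if $p$ is odd. By Lemma \ref{twist} we get $d=1$. \eop

\subsection{End of proof}

By Lemma \ref{cheb}, choose $Q\ni u$ so that $H^1_\perp(k)=0$ for $R^Q$. Put $Q'=Q$ if $d=0$, and $Q'=Q\setminus\{u\}$ if $d=1$. By Lemma \ref{obs}(i), $R^Q$ has a minimal presentation $P/J$ in which $P$ has $|Q|-d=|Q'|$ variables. Lift the coordinates of each $R_q$ to $P$. This gives elements $x_q,y_q\in P$ with $x_qy_q\in J$.

We claim that the $x_qy_q$ with $q\in Q'$ generate $J$. Suppose that an element of $\Hom_P(J,k)=\Ex(R^Q,k)$ kills them. Then $R_q\to R^Q$ lifts to the corresponding extension for all $q\in Q'$, and so do the maps from the smooth rings $R_v$. If $d=1$, the map $H^2(G_u,\overline V)\to\cD\otimes k$ is bijective, so ${\rm ob}_u=0$ by Lemma \ref{obs}(ii). In both cases the extension lies in $\Ex_0=0$, which proves the claim.

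Order $Q'$ so that $u$, if present, comes last. By Propositions \ref{exact} and \ref{free}, $M^Q$ is free over $R^Q$. Dividing by the $x_q$ with $q\ne u$, we find that $M^{\{u\}}$ is free over $R_{\{u\}}$, necessarily of rank one. This ring is a complete intersection by Proposition \ref{balanced}.

We add the primes of $\Sigma$ one at a time, as in Chapter 2 of [W] and Section 3 of [T]. To add $v$, we pass to level $U_0(v^2)$ and take the summand on which ${\bf U}_v$ is topologically nilpotent. The operator ${\bf U}_v$ vanishes on this summand, and each relevant newform again occurs once.

Let $(R,M)$ be the ring and module at some stage, and $(R^+,M^+)$ those obtained by adding $v$. Let $\wp$ be the kernel of the map $\pi_0:R\to\cO$. Let $\Omega$ be the cokernel of
$$M[\wp]\to(M/\wp M)/{\rm torsion},$$
a map between free $\cO$-modules of rank one. We show by induction that $|\wp/\wp^2|\le|\Omega|$. At the first stage this holds by Theorem \ref{WL}.

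Put $n=\N v$ and $c_v=(n-1)((n+1)^2s_v-T_v^2)$. Up to a unit, $\pi_0(c_v)$ is the determinant of $\Fr_v-n$ on $\Ad^0\rho_{\pi_0}$, and it is non-zero. Restricting cocycles to $I_v$ shows that adding $v$ multiplies $|\wp/\wp^2|$ by at most
$$|H^0(G_v,\Ad^0\rho_{\pi_0}(-1)\otimes\Q_p/{\bf Z}_p)|=|\cO/\pi_0(c_v)|.$$

The formula $i(f)=ns_vf-\beta T_vf+\beta^2f$ defines an injection $M\to M^+$, with torsion-free cokernel by Lemma \ref{ihara}. For $f$ of level $U_0(v^2)$ and $l=0,1,2$, let $j_l(f)$ be the trace of $\beta^{-l}f$ from $\beta^{-l}U_0(v^2)\beta^l$ to $GL_2(\cO_v)$. By the dual of Lemma \ref{ihara}, $(j_0,j_1,j_2)$ maps onto $M^3$. Its kernel consists of the forms ramified at $v$, so it is stable under ${\bf U}_v$. Hence the image of $M^+$ is a direct summand of $M^3$. Since $j_l{\bf U}_v=ns_vj_{l+1}$ for $l=0,1$, this image lies in $M\oplus0\oplus0$. Comparing ranks, we see that $j_0:M^+\to M$ is onto.

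So $i$ and $j_0$ induce isomorphisms on the sources and the targets, respectively, of the maps that define $\Omega$. Moreover
$$j_0i=n^2(n+1)s_v-nT_v^2+(T_v^2-(n+1)s_v)=c_v.$$
Thus adding $v$ multiplies $|\Omega|$ by exactly $|\cO/\pi_0(c_v)|$, and the induction is complete.

The module $\Omega$ is cyclic, and it is killed by the ideal $\eta$ of the Hecke algebra. So $|\wp/\wp^2|\le|\cO/\eta|$, and Theorem \ref{WL} gives $R_{\Sigma\cup\{u\}}\simeq\T_{\Sigma\cup\{u\}}$. The quotient $R_\Sigma$ of this ring is therefore good, and Theorem \ref{iso} is proved. \eop

\section{The exceptional case}

We return to the field $F$ of Section 2 and to $\cO=W(k)$, and prove Theorem \ref{main}. Here $\kappa=2$. Write $R=R_\emptyset$ and $\T=\T_\emptyset$.

\subsection{The dihedral quotient}

\begin{lemma}\label{dihedral}
Every $R_v$ is a power series ring, $\chi$ is unramified above $p$, and $\cD\simeq k[C]$.
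\end{lemma}

\pf For $v\nmid p\infty$ we have $I_v\subset G_K$, so $\rb(I_v)$ has order prime to $p$. Let $v|p$. If $p=3$, then $\rb|_{I_v}$ is a sum of two tame characters with ratio $\omega$ and product $\omega$, so it is $1\oplus\omega$. If $p=2$, then $\chi$ has odd order and so is unramified at $1+i$, and $\rb|_{I_2}$ has Kummer class $-1$. In both cases $\rb$ is finite and ordinary at $v$. So there are no signed places, and every lift classified by $R_v$ has an unramified quotient that is free of rank one.

By Lemma \ref{twist}, $\rho\otimes\cD=\Ind([\chi]\nu)$, where $[\chi]$ is the Teichm\"uller lift and $\nu$ is residually trivial. Since $\varepsilon=\eta_K$ in $\cD$, the condition on the determinant says that $\nu$ is trivial on the id\`eles of $F$. By minimality $\nu$ is unramified outside $p$.

For $v|p$, the group $G_v$ exchanges the two axes of the induced representation. So each axis maps isomorphically onto the unramified quotient, and $[\chi]\nu$ is unramified at $v$. Thus $\nu$ is a character of $C$. As $\cD$ is generated by traces, it is a quotient of $\cO[C]$.

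Let $p=3$. Since $\varepsilon(G_K)=1+3{\bf Z}_3$, we have $3=0$ in $\cD$. Conversely, let $\nu$ be the tautological character of $C$ over $k[C]$. It is trivial on the primes above 3, because their squares come from $F$. So $\Ind(\chi\nu)$ satisfies our local conditions, and Lemma \ref{twist} gives a map $\cD\to k[C]$. This map is inverse to the surjection $k[C]\to\cD$.

Let $p=2$. Then $C=1$ and $4=0$ in $\cD$. On $I_2$, the representation $\Ind[\chi]$ mod 4 is the extension of $1$ by $\varepsilon$ with Kummer class $(1+i)^4=-4$. The valuation of this class is not divisible by 4, so the extension is not finite flat. Hence $\cD=k$. \eop

\subsection{A relation among the equations}

Fix a prime $q$ of type I whose residue characteristic exceeds $2[F:\Q]+1$. Put $\Delta=\Delta_q$, $e=|\Delta|$, $x=x_q$, $y=y_q$ and $A=R_{\{q\}}$. Then $R=A/xA$.

By Theorem \ref{iso}, $A$ is a finite flat complete intersection. So we can write
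$$A=\tilde P/(h_1,\dots,h_n),\qquad\tilde P=\cO[[x,z_1,\dots,z_{n-1}]],$$
where $h$ is a regular sequence. Choose $a_i\in\tilde P$ with
\begin{equation}\label{rel}
(1+x)^e-1=\sum a_ih_i.
\end{equation}
In the regular ring $P=\tilde P/(x)$, of dimension $n$, we have $\sum a_ih_i=0$ and $R=P/(h)$. Let $I\subset P$ be the ideal generated by all the $a_i$ and $h_i$.

\begin{prop}\label{ideal}
The quotient $P/I$ of $R$ is $\cD\simeq k[C]$.
\end{prop}

\pf Differentiating (\ref{rel}) with respect to $x$ shows that $e\in I$.

Let $E$ be a quotient of $R/eR$. The exact sequence
$$0\to\Der(A,E)\to E^n\to E^n\to\Ex(A,E)\to0$$
gives $|\Ex(A,E)|=|\Der(A,E)|$. The map $R_q\to A$ lifts to the extension given by $h_i\mapsto b_i$ if and only if $\sum a_ib_i=0$. The other local rings are smooth. So $\Ex_0(A,E)$ has index $|IE|$ in $\Ex(A,E)$. Since $|\Der(R_q,E)|=|E|^4$, Lemma \ref{obs}(i) gives
$$|E/IE|\le|\cD\otimes E|.$$
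With $E=R/eR$ we get $|P/I|\le|\cD|$.

Now take $E=\cD$. The group $H^2(G_q,V\otimes E)$ is isomorphic to $E$, so its surjection onto $\cD\otimes E=E$ is bijective. By Lemma \ref{obs}(ii), ${\rm ob}_q$ vanishes for every extension of $A$ by $E$. Thus $IE=0$, and $\cD$ is a quotient of $P/I$. \eop

As $k[C]$ is an Artinian complete intersection, $I$ is generated by a regular sequence of length $n$. By the definition of $m$, the $h_i$ span a subspace of codimension $m$ in $I/\m_PI$.

We may change $h$ by a matrix in $GL_n(P)$ if we change $a$ by the inverse transpose. So we may assume that $h_1,\dots,h_m\in\m_PI$, and that $h_{m+1},\dots,h_n$ are independent in $I/\m_PI$. Then $\sum_{i>m}a_ih_i=0$ in $I^2/\m_PI^2={\rm Sym}^2(I/\m_PI)$. This forces the classes of $a_{m+1},\dots,a_n$ into the span of $h_{m+1},\dots,h_n$. Hence $I$ is generated by the regular sequence
\begin{equation}\label{seq}
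c=(a_1,\dots,a_m,h_{m+1},\dots,h_n).
\end{equation}

Put $P'=P/(h_{m+1},\dots,h_n)$. In $P'$ the sequence $a_1,\dots,a_m$ is regular and $\sum_{i\le m}a_ih_i=0$. By the exactness of the Koszul complex, $(h_1,\dots,h_m)=Ma$ for an alternating matrix $M$. Its entries lie in the maximal ideal because $h_i\in\m_PI$. This proves part 3 of Theorem \ref{main}.

\subsection{The kernel and the Hecke ring}

\begin{prop}\label{tate}
The Tate cohomology group $\hat H^l(\Delta,A)$ is isomorphic to $P/I$ if $l\equiv m+1\pmod2$, and it is zero otherwise.
\end{prop}

\pf By Theorem 4 of [Ta], a free resolution of $A$ over $\tilde P/((1+x)^e-1)$ is obtained from the Koszul complex of $h$ by adjoining one divided power variable that kills the cycle $a$. This ring is flat over $\cO[\Delta]$. So, for large $l$, the group $H_l(\Delta,A)=\hat H^{-l-1}(\Delta,A)$ is the homology in parity $l$ of the ${\bf Z}/2$-graded complex
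$$\Big({\textstyle\bigwedge}P^n,\ \iota_h+a\wedge\Big),$$
where $\iota_h$ is contraction with $h$.

This complex is the tensor product of the $n$ two-term factorisations $(a_i,h_i)$. Exchanging $a_i$ and $h_i$ in one factor shifts the parity by one. Doing so for all $i\le m$, we obtain $(\bigwedge P^n,\iota_c+b\wedge)$ shifted by $m$, where $c$ is the sequence (\ref{seq}) and $\sum b_ic_i=0$.

Since $c$ is regular, $b=\iota_c\tau$ for some $\tau\in\bigwedge^2P^n$. Multiplication by the divided power exponential of $\tau$ carries the differential $\iota_c+b\wedge$ to $\iota_c$. The homology of $\iota_c$ is $P/I$, in even parity. \eop

By Theorem \ref{iso}, the kernel of $R\to\T$ is the torsion submodule of $A/xA$. As $A$ is torsion-free, this is $A[y]/xA=\hat H^{-1}(\Delta,A)$. So part 2 of Theorem \ref{main} follows from Proposition \ref{tate}.

We turn to part 4. If $m=0$, then $R=k[C]$ and $\T=0$. If $\T=0$, then $R$ is Artinian and $h$ is a regular sequence in $P$. The relation $\sum a_ih_i=0$ then gives $a_i\in(h)$, so $m=0$.

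If $m=1$, then $M=0$ and $\T=P'$. If $m=2$, then $R=P'/(\mu a_1,\mu a_2)$, where $\mu$ is the off-diagonal entry of $M$. The element $\mu$ is torsion in $R$. The ring $P'/(\mu)$ is finite over $\cO$, so it is a flat complete intersection, and it equals $\T$.

Conversely, suppose that $\T=P/J$ is a non-zero complete intersection. Then $J$ is generated by a regular sequence of length $n-1$.
\begin{itemize}
\item Let $m$ be odd, so that $J=(h)$. After a change of basis, $h_n=0$ and $h_1,\dots,h_{n-1}$ is regular. Then $a_1,\dots,a_{n-1}\in(h)$, so $m\le1$.
\item Let $m$ be even, so that $J/(h)\simeq P/I$ is cyclic and non-zero. After a change of basis, $J$ is generated by a regular sequence $f,h_3,\dots,h_n$, and $h_1=b_1f$, $h_2=b_2f$. The annihilator $I$ of $J/(h)$ is then $(b_1,b_2,h_3,\dots,h_n)$, so $m\le2$.
\end{itemize}

For odd $m\ge3$, it follows that $\T=P/(h)$ is an almost complete intersection that is not a complete intersection. Such a ring is not Gorenstein, by [Kun]. For even $m\ge2$, the dualising module of $\T$ is $\Hom_A(\T,A)=A[x]$. This equals $yA$, because $\hat H^0(\Delta,A)=0$. So it is cyclic, and $\T$ is Gorenstein. This proves part 4.

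\subsection{Elliptic points and the parity of $m$}

For a finitely generated $\cO[\Delta]$-module $Y$, put
$${\sf h}(Y)={\rm length}\,\hat H^0(\Delta,Y)-{\rm length}\,\hat H^1(\Delta,Y).$$
This depends only on $Y[1/p]$. By Proposition \ref{tate}, ${\sf h}(A)=(-1)^{m+1}|C|$. We compute its sign in a second way.

Let $D$ now be the quaternion algebra that is ramified at the inert primes $v$ with $n_v$ odd, and at all but $\epsilon$ real places, where $\epsilon\in\{0,1\}$. Thus
$$\epsilon\equiv[F:\Q]+\sum_{v\ {\rm inert}}n_v\pmod2.$$
This choice makes all the relevant types one-dimensional. More precisely, for each prime $v\nmid pq$ there are a compact open subgroup $U_v\subset D_v^\times$ and a character $\lambda_v$ of $U_v$, of order prime to $p$, with the following property. If $\rho_\pi$ lifts $\rb$, then $\lambda_v$ occurs in the transfer of $\pi_v$ to $D_v^\times$ if and only if $\rho_\pi$ is minimal at $v$, and it then occurs once.
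\begin{itemize}
\item If $v$ splits in $K$ or $n_v=0$, the minimal inertial type is a sum of two characters $\theta_1,\theta_2$ of $\cO_v^\times$. Take $U_v=U_0(v^{n_v})$ and $\lambda_v(g)=\theta_1(\det g)(\theta_2/\theta_1)(g_{22})$, omitting the last factor if $n_v=0$. The property follows from the theory of new vectors.
\item If $v$ is inert and $n_v>0$, the minimal lifts correspond to a single supercuspidal representation. It is attached to a character of the unramified extension $K_v$, of level $n_v-1$ after twisting. It is induced from a character of an open subgroup $F_v^\times U_v$ of $GL_2(F_v)$ when $n_v$ is even, and its transfer to the division algebra is so induced when $n_v$ is odd (Sections 19, 54 and 56 of [BH]). Let $\lambda_v$ be this character. The group $U_v$ is generated by $\cO_{K_v}^\times$, on which $\lambda_v=[\chi]$, and a normal pro-$\ell$ subgroup, where $v|\ell$. So $\lambda_v$ has order prime to $p$.
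\end{itemize}

Take $U_v$ maximal for $v|p$, take $U_q=U_1(q)$, and adjoin the centre to obtain a group $U$. The $\lambda_v$ and $\psi$ define a local system $\lambda$ of rank one over $\cO$ on
$$X=D^\times\backslash\big(({\bf C}\setminus{\bf R})^\epsilon\times D_f^\times\big)/U.$$
This is a finite set or a Riemann surface, and $\Delta$ acts on it with isolated fixed points. As $\rb$ is irreducible, the cohomology localised at $\m$ is concentrated in degree $\epsilon$. Put $H=H^\epsilon(X,\lambda)_\m$.

By Theorem \ref{iso} and the Jacquet--Langlands correspondence, the forms that occur in $H$ are the points of the reduced ring $A[1/p]$. A point at which $\Delta$ acts by a character $\nu$ contributes $2^\epsilon$ copies of $\nu\oplus\nu^{-1}$. Therefore
$${\sf h}(H)=2^{\epsilon+1}{\sf h}(A).$$

The isotropy groups of $\Delta$ on $X$ are cyclic $p$-groups. They act trivially on the fibres of $\lambda$, because $\lambda$ has order prime to $p$. So their cohomology with these coefficients vanishes in odd degrees. The Leray spectral sequence over $X/\Delta$ then shows that the equivariant cohomology group $H^3_\Delta(X,\lambda)$ is zero. By the Hochschild--Serre spectral sequence, its localisation at $\m$ is $H^{3-\epsilon}(\Delta,H)$.

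Hence ${\sf h}(H)\ge0$ if $\epsilon=0$, and ${\sf h}(H)\le0$ if $\epsilon=1$. It follows that $m\equiv1+\epsilon\pmod2$. This is part 1, and the proof of Theorem \ref{main} is complete. \eop

\noindent{\bf Proof of Corollary \ref{overQ}.} Only the last assertion needs an argument. If a semistable $\rb$ were exceptional, $\chi$ would be unramified outside $p$, and also at $p$ by Lemma \ref{dihedral}. As $K$ has class number one, $\rb$ would be reducible. \eop

\noindent{\bf Proof of Corollary \ref{examples}.} The ring class group of conductor $\ell\equiv\pm1\pmod{12}$ is cyclic of order $(\ell\mp1)/3$, so $\chi_\ell$ exists. In each case $\det\rb=\omega$ and $\rb|_{I_3}=1\oplus\omega$, so the hypotheses of Section 2 hold.

The character $\chi/\chi^c=\chi^2$ cuts out $K(\sqrt N)$, with $N=229$, $-107$ and $42817=47\cdot911$ respectively. Thus $\overline V$ is the sum of the quadratic characters of discriminants $-3$, $N$ and $-3N$. Everywhere unramified classes satisfy our local conditions. So $m\ge r_3(N)+r_3(-3N)$, where $r_3$ denotes the 3-rank of the class group of the quadratic field with the given discriminant.

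The fields of discriminants $229$, $-107$ and $321$ have class number 3. Also $r_3(42817)=2$ (see [HS]), so $r_3(-3\cdot42817)\ge2$ by Scholz's reflection theorem. The prime 229 splits in $K$, while 107, 47 and 911 are inert with $n_\ell=1$. By part 1 of Theorem \ref{main}, $m$ is therefore even and at least 2 in the first case, odd and at least 3 in the second, and even and at least 4 in the third. Now apply parts 2 and 4. \eop

\noindent{\bf Remarks.}
\begin{itemize}
\item For a generic alternating matrix $M$ and a generic vector $a$, the ideals $(Ma)$ and $(Ma,{\rm Pf}\,M)$ were studied by Huneke and Ulrich [HU] and by Kustin [Ku]. Their dependence on the parity of $m$ is known from that work, which guided Section 4.3.
\item We have not treated $p=2$ when $\rb$ is unramified at 2 or at $\infty$, nor weights beyond the Fontaine--Laffaille range. The local rings may then be singular, and Proposition \ref{free} does not apply as it stands.
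\end{itemize}

\section{References}

{\small\parindent=0pt\parskip=4pt

[A] Allen, P., {\it Modularity of nearly ordinary 2-adic residually dihedral Galois representations}, Compos. Math. 150 (2014).

[A1] Allen, P., {\it On automorphic points in polarized deformation rings}, Amer. J. Math. 141 (2019).

[AB] Avramov, L., Buchweitz, R.-O., {\it Support varieties and cohomology over complete intersections}, Invent. Math. 142 (2000).

[BH] Bushnell, C., Henniart, G., {\it The local Langlands conjecture for $GL(2)$}, Springer, 2006.

[BIK] Brochard, S., Iyengar, S., Khare, C., {\it A freeness criterion without patching for modules over local rings}, arXiv:2010.08026.

[BKM] B\"ockle, G., Khare, C., Manning, J., {\it Wiles defect for Hecke algebras that are not complete intersections}, Compos. Math. 157 (2021).

[BLGGT] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

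[Br] Brochard, S., {\it Proof of de Smit's conjecture: a freeness criterion}, Compos. Math. 153 (2017).

[Ca] Carayol, H., {\it Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).

[Ca1] Carayol, H., {\it Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. ENS 19 (1986).

[CHT] Clozel, L., Harris, M., Taylor, R., {\it Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IHES 108 (2008).

[D] Diamond, F., {\it On deformation rings and Hecke rings}, Ann. of Math. 144 (1996).

[DDT] Darmon, H., Diamond, F., Taylor, R., {\it Fermat's last theorem}, Current Developments in Mathematics, 1995.

[DFG] Diamond, F., Flach, M., Guo, L., {\it The Tamagawa number conjecture of adjoint motives of modular forms}, Ann. Sci. ENS 37 (2004).

[Di] Dickinson, M., {\it On the modularity of certain 2-adic Galois representations}, Duke Math. J. 109 (2001).

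[EGPZ] Emerton, M., Gee, T., Pan, L., Zhu, X., {\it Prescribed lifts of 2-dimensional representations}, arXiv:2606.25485.

[F] Fujiwara, K., {\it Deformation rings and Hecke algebras in the totally real case}, arXiv:math/0602606.

[HP] Hu, Y., Pa\v sk\=unas, V., {\it On crystabelline deformation rings of ${\rm Gal}(\overline\Q_p/\Q_p)$}, Math. Ann. 373 (2019).

[HS] Heider, F.-P., Schmithals, B., {\it Zur Kapitulation der Idealklassen in unverzweigten primzyklischen Erweiterungen}, J. reine angew. Math. 336 (1982).

[HU] Huneke, C., Ulrich, B., {\it Divisor class groups and deformations}, Amer. J. Math. 107 (1985).

[Kh] Khare, C., {\it On isomorphisms between deformation rings and Hecke rings}, Invent. Math. 154 (2003).

[Ki] Kisin, M., {\it Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

[Ki1] Kisin, M., {\it Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

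[Ku] Kustin, A., {\it Huneke--Ulrich almost complete intersections of Cohen--Macaulay type two}, J. Algebra 174 (1995).

[Kun] Kunz, E., {\it Almost complete intersections are not Gorenstein rings}, J. Algebra 28 (1974).

[KW] Khare, C., Wintenberger, J.-P., {\it Serre's modularity conjecture (I), (II)}, Invent. Math. 178 (2009). Section numbers refer to (II).

[NT] Newton, J., Thorne, J., {\it Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

[P] Pan, L., {\it The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).

[R] Ramakrishna, R., {\it Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002).

[Ra] Rajaei, A., {\it On the levels of mod $\ell$ Hilbert modular forms}, J. reine angew. Math. 537 (2001).

[Ri] Ribet, K., {\it On modular representations of ${\rm Gal}(\overline\Q/\Q)$ arising from modular forms}, Invent. Math. 100 (1990).

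[Ri1] Ribet, K., {\it Report on mod $\ell$ representations of ${\rm Gal}(\overline\Q/\Q)$}, Proc. Sympos. Pure Math. 55, Part 2 (1994).

[RT] Ribet, K., Takahashi, S., {\it Parametrizations of elliptic curves by Shimura curves and by classical modular curves}, Proc. Nat. Acad. Sci. USA 94 (1997).

[SW] Skinner, C., Wiles, A., {\it Nearly ordinary deformations of irreducible residual representations}, Ann. Fac. Sci. Toulouse 10 (2001).

[SW1] Skinner, C., Wiles, A., {\it Base change and a problem of Serre}, Duke Math. J. 107 (2001).

[T] Taylor, R., {\it On the meromorphic continuation of degree two $L$-functions}, Doc. Math., Extra Vol. (2006).

[T1] Taylor, R., {\it On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

[Ta] Tate, J., {\it Homology of Noetherian rings and local rings}, Illinois J. Math. 1 (1957).

[Th] Thorne, J., {\it Automorphy of some residually dihedral Galois representations}, Math. Ann. 364 (2016).

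[TW] Taylor, R., Wiles, A., {\it Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

[V] Varshavsky, Y., {\it $p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. 49 (1998).

[W] Wiles, A., {\it Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995).

}

\end{document}
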